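# Failure of scattering in the homogeneous energy space for defocusing nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that finite energy solutions of the defocusing nonlinear Schrödinger equation on $\mathbb R^n$, with or without an inverse-square potential, need not scatter in $\dot H^1$. This holds for all $n\ge2$ and $1+4/n<p<1+4/(n-1)$, and for the cubic equation on $\mathbb R^2$. The data are smooth and their energy can be arbitrarily small. Almost all of the energy stays in a paraboloid for all time, and no phase correction restores scattering. Such data are dense in the energy space. In particular, the finite mass assumption cannot be removed from the classical energy scattering theorems. The solution consists of a beam and an infinite sequence of lenses, made of dark solitons, which keep refocusing it.

## 1. Introduction

We study the long time behavior of the defocusing equation
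$$i\partial_tu-H_au=|u|^{p-1}u,\qquad u|_{t=0}=u_0,\qquad H_a=-\Delta+a|x|^{-2},\tag{1.1}$$
on $\mathbb R^n$, where $a>-(n-2)^2/4$ if $n\ge3$ and $a=0$ if $n=2$. Its energy and energy space are
$$E(u)=\frac12\int\Big(|\nabla u|^2+\frac{a|u|^2}{|x|^2}\Big)dx+\frac1{p+1}\int|u|^{p+1}dx,\qquad \mathcal E=\dot H^1\cap L^{p+1}.$$
The question is whether finite energy alone makes a solution asymptotically free, in the sense that
$$\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{\dot H^1}=0\quad\text{for some }u_+\in\dot H^1.\tag{1.2}$$
The following positive results are known.

**Theorem A.** *The solution of (1.1) satisfies (1.2) in each of the following cases.*

- *$p=1+4/(n-2)$, $u_0\in\mathcal E$, and either $n\ge3$, $a=0$ ([CKSTT, RV, V]) or $n=3$, $a>-\frac14+\frac1{25}$ ([KMVZZ] together with [M]).*
- *$a=0$, $u_0\in\mathcal E\cap L^2$, and either $1+4/n<p<1+4/(n-2)$ ([GV, N]) or $(n,p)=(2,3)$ ([D]).*

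When $a\ne0$, the passage from $e^{-itH_a}$ to $e^{it\Delta}$ is due to Mizutani [M, Theorem 2.2]: for every $f\in\dot H^1$ there is $f_+\in\dot H^1$ such that
$$\|e^{-itH_a}f-e^{it\Delta}f_+\|_{\dot H^1}\to0\quad(t\to\infty).\tag{1.3}$$

The second case of Theorem A assumes finite mass, although neither the global existence theory [Co] nor the statement (1.2) needs it. We prove that this assumption is essential. Write $x=(x_1,x')\in\mathbb R\times\mathbb R^{n-1}$.

**Theorem 1.1.** *Let $n\ge2$ and suppose that*
$$1+\frac4n<p<1+\frac4{n-1}\qquad\text{or}\qquad(n,p)=(2,3).$$
*For any $E_0>0$ and $0<\theta<1$ there is $u_0\in C^\infty\cap\mathcal E$ with $E(u_0)=E_0$ whose solution has the following properties.*

- *There are $v,\rho>0$ such that*
$$\liminf_{t\to\infty}\ \frac12\int_{|x_1-vt|\le\theta vt,\ |x'|\le\rho\sqrt t}|\partial_1u(t,x)|^2dx\ge(1-\theta)E_0.\tag{1.4}$$
- *For every $u_+\in\dot H^1$ and every real measurable function $\Xi(t,\xi)$,*
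$$\liminf_{t\to\infty}\ \frac12\|u(t)-e^{i\Xi(t,D)}u_+\|_{\dot H^1}^2\ge(1-\theta)E_0.\tag{1.5}$$
*The same holds with $e^{-itH_a}$ in place of $e^{i\Xi(t,D)}$.*

*Moreover, the smooth data for which these last lower limits are positive for all $u_+$ and $\Xi$ are dense in $\mathcal E$.*

**Remark 1.2.**

1. A solution is a weakly continuous map $u:\mathbb R\to\mathcal E$ which solves (1.1) in distributions and satisfies $E(u(t))\le E(u_0)$. It exists as a weak limit of the $H^1$ solutions of [OSY], and it is unique by the Strichartz estimates of [BPST]. Our proof does not use uniqueness.
2. To our knowledge, the theorem is new even for $a=0$. In that case the scattering data are also dense in $\mathcal E$, by Theorem A.
3. We do not settle the range $1+4/(n-1)\le p<1+4/(n-2)$, which contains the cubic equation on $\mathbb R^3$. Our data would have infinite energy there.

The exponent $1+4/(n-1)$ comes from the scattering theory for rough potentials. The energy bounds the potential $|u|^{p-1}$ in $L^{(p+1)/(p-1)}$. At the energy-critical power this is the class $L^{n/2}$ treated in [M]. For time-independent potentials, Ionescu and Schlag [IS] proved asymptotic completeness up to $L^{(n+1)/2}$. Beyond that exponent, a potential concentrated in a paraboloid can have a positive eigenvalue (Ionescu and Jerison [IJ]; see also [FS]). The condition $p<1+4/(n-1)$ says exactly that $(p+1)/(p-1)>(n+1)/2$, and we borrow the geometry of [IJ].

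The difficulty is that the solution must generate the trapping potential itself, although the nonlinearity is repulsive. We place a lens at each distance $T=4^k$, of length $T$, width about $\sqrt T$ and amplitude about $T^{-1/(p-1)}$. The masses of the lenses diverge, but their energies are summable. A smooth well in the density would fill up before the beam had passed, so we use stationary dark solitons. Their position oscillates rapidly in $x_1$, and the beam feels an averaged potential which is quadratic. Each lens is controlled only until the beam has passed it, by a local argument whose only global input is the energy bound. Hence errors made at one lens are not amplified by the later ones.

Periodic lens guides [KL] and guiding by dark solitons [LY] are classical in optics. We also use testing by wave packets [IT] and a normal form in the spirit of [S]. Non-scattering is well known for the long-range powers $p\le1+2/n$ [Ba]. Recently, Chen [Ch] used distant parts of the data to destroy modified scattering with a fixed profile for the one-dimensional cubic equation. The obstruction there lies in the phase. Here the nonlinearity is short-range, and the energy concentrates on a null set of velocities.

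**Organization of the paper.** Section 2 constructs the lenses and the beam. Section 3 proves the stability of one lens. Theorem 1.1 is proved in Section 4. Appendix A constructs a truncated dark soliton.

**Notation.**

- $m=n-1$, $\alpha=p-1$, $F(u)=|u|^\alpha u$, $\mathcal L=i\partial_t+\Delta$ and $\langle f,g\rangle=\int f\bar g$. We write $\|\cdot\|_s$ for the spatial $L^s$ norm.
- $\delta=1/\alpha-m/4$. Our assumption on $p$ gives $0<\delta\le1/4$.
- $r=p+1$ and $q=4r/(n\alpha)$. The pair $(q,r)$ is Strichartz admissible and $2<q\le r$, with $q=r$ only if $(n,p)=(2,3)$. We set $S=L^q_tL^r_x$ and $S'=L^{q'}_tL^{r'}_x$. On any product of a time interval and a spatial region,
$$\|F(f)\|_{S'}\le\|f\|_S^{q-1}\quad\text{if }\|f\|_{L^\infty L^r}\le1.\tag{1.6}$$

## 2. The lenses and the beam

Let $k_0$ be a large integer and $t_0=\frac34 4^{k_0}$. For $k\ge k_0$ set
$$T=4^k,\quad \ell=k^{1/10},\quad B=c_*\ell^3,\quad R=T^{\delta/(4n+24)},\quad J_k=[t_0,3T],\quad I_k=[\tfrac34T,3T],$$
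where $c_*>0$ is fixed in Subsection 2.2. The intervals $I_k$ tile $[t_0,\infty)$. We use the variables $X=x_1/T$ and $y=(y_2,\dots,y_n)=x'/\sqrt T$.

Constants are independent of $k$ and $k_0$. We write $A\lessapprox A'$ if $A\le C_\epsilon T^\epsilon A'$ for every $\epsilon>0$, and $O(T^-)$ for a quantity bounded by $CT^{-c}$ with some $c>0$. Note that
$$k^C\lessapprox1,\qquad e^{CB^2}\lessapprox1,\qquad R\le T^{1/128},\qquad\sum_ke^{-c\ell}<\infty.$$

### 2.1. A stable focusing system

**Lemma 2.1.** *There are $0\le g\in C_0^\infty((1,2))$ and $0<\nu_0\le1/20$ with the following property. For $2\le j\le n$ put*
$$\omega_j(x_1)=\sum_{l\in\mathbb Z,\ l\equiv j\ (\mathrm{mod}\ m)}4^{-2l}g(4^{-l}x_1).$$
*Then the equation $iw\partial_1G_j+\partial_j^2G_j=\omega_jx_j^2G_j$ has a smooth solution $G_j(x_1,x_j,w)$ for $x_1>0$, $|w-1|\le\nu_0$, such that $\|G_j\|_{L^2(dx_j)}=1$ and*
$$|\partial_X^{i_1}\partial_{y_j}^{i_2}\partial_w^{i_3}G_j|\le Ck^{i_3}T^{-1/4}e^{-cy_j^2},\qquad \tfrac12\le X\le4.\tag{2.1}$$

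*Proof.* The $\omega_j$ are rescalings of one another, so it suffices to treat $j\equiv0$. Then $\omega:=\omega_j$ equals $g$ on $[1,4^m]$. If
$$w^2\lambda''+4\omega\lambda=0,\qquad w\operatorname{Im}(\bar\lambda\lambda')=2,\tag{2.2}$$
then $G_j=\pi^{-1/4}\lambda^{-1/2}\exp(iw\lambda'x_j^2/4\lambda)$ is a normalized solution. The map $(\mathcal M\lambda)(x_1)=2^{-m}\lambda(4^mx_1)$ acts on the solutions of the differential equation in (2.2), with determinant one.

Take $w=1$ and $g=sg_0$, where $0\le g_0\in C_0^\infty((1,2))$ is nonzero. At $s=0$ we have $\operatorname{tr}\mathcal M=2^m+2^{-m}>2$. Let $s_1$ be the first Dirichlet eigenvalue of $-\lambda''=4sg_0\lambda$ on $[1,4^m]$. The derivatives of its eigenfunction at the two endpoints have opposite signs. Thus, at $s=s_1$, $\mathcal M$ has a negative eigenvalue and $\operatorname{tr}\mathcal M\le-2$. Fix $s\in(0,s_1)$ such that $\operatorname{tr}\mathcal M=0$.

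For $w$ near $1$, the eigenvalues of $\mathcal M$ are then non-real and of modulus one. After conjugation and normalization, an eigenvector satisfies (2.2) and
$$\lambda(4^mx_1)=2^me^{i\vartheta(w)}\lambda(x_1),$$
with smooth dependence on $w$. Iterating this identity $O(k)$ times gives (2.1). ∎

### 2.2. The lenses

The building block is given by the following lemma, proved in Appendix A.

**Lemma 2.2.** *There is an even function $0<W\in C^\infty(\mathbb R)$, decaying exponentially with all its derivatives, such that the following holds for any fixed $c_*$ and all large $k$. There is a smooth nowhere vanishing function $\mathcal U(s,\zeta)$ on $[0,3B^2]\times\mathbb R^m$, with $\partial^\gamma\mathcal U/\mathcal U$ bounded for every $\gamma$, which satisfies*
$$|\mathcal U|\le Ce^{-|\zeta|/R^2},\qquad|\partial_{s,\zeta}^\gamma\mathcal U|\lessapprox R|\mathcal U|\quad(|\gamma|\le2),\tag{2.3}$$
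$$\|i\partial_s\mathcal U+\Delta_\zeta\mathcal U-F(\mathcal U)\|_2\le T^{-1},\tag{2.4}$$
$$|\mathcal U|^\alpha=1-W(\zeta_1)+O(T^-)\qquad(|\zeta|\le R).\tag{2.5}$$

Next we choose the path of the soliton. Let $\Gamma_0$ be a smooth $12$-periodic function with $|\Gamma_0|\le3$ which crosses $[-2,2]$ twice per period with slope $\pm1$, and otherwise stays outside this interval. Let $\Gamma_1$ be smooth and $12$-periodic, with mean zero, and equal to $-\Gamma_0^2$ where $|\Gamma_0|\le2$. Fix $c_1>0$ with $c_1\|g\|_\infty\|\Gamma_1\|_\infty\le1/2$, and define
$$\Gamma(\tau,X)=\Gamma_0(\varphi),\qquad\text{where }\ \tau=\varphi+c_1g(X)\int_0^\varphi\Gamma_1.$$
This function is smooth and $12$-periodic in $\tau$. Set $c_*=12/(rc_1\int W)$.

The $k$-th lens will focus in the direction $j\in\{2,\dots,n\}$ with $j\equiv k\pmod m$. Put
$$K(\tau,X,y_j)=\frac r2B^2\big[1-W\big(B(y_j-\ell\Gamma(\tau,X))\big)\big],$$
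and let $[K]$ be its mean in $\tau$. For $|y_j|\le\ell$, the set where $|\Gamma|>2$ contributes $O(e^{-c\ell})$ to the mean of the $W$ term. Changing variables to $\sigma=\Gamma$ and using that $W$ is even, we obtain
$$\begin{aligned}[K]&=\frac r2B^2-\frac r{12}\int_{\mathbb R}B^2W(B(y_j-\ell\sigma))\,(1-c_1g(X)\sigma^2)\,d\sigma+O(e^{-c\ell})\\&=g(X)y_j^2+h_k(X)+O(e^{-c\ell}),\qquad|y_j|\le\ell.\end{aligned}\tag{2.6}$$
Here $h_k$ is a real linear combination of $1$ and $g$ with coefficients $O(B^2)$.

Let $\beta:\mathbb R\to[0,1]$ be smooth, zero for $X\le0$, positive for $X>0$, equal to $e^{-1/X}$ for small $X>0$ and to $1$ for $X\ge1$. Set $\beta_k(X)=\beta(R(X-1))\beta(R(2-X))$ and $b=B\beta_k(X)$. The $k$-th lens is
$$\Theta_k(t,x)=T^{-1/\alpha}b^{2/\alpha}\,\mathcal U\big(b^2(t-t_0)/T,\ \zeta\big),\qquad\zeta=b\big(y-\ell\Gamma(RX,X)e_j\big),\quad t\in J_k,$$
where the coordinates are ordered so that $\zeta_1$ corresponds to $y_j$. We often write $\Theta=\Theta_k$. The linearization of $F$ at $\Theta$ is $z\mapsto V_1z+V_2\bar z$, with
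$$V_1=\frac r2|\Theta|^\alpha,\qquad V_2=\frac\alpha2|\Theta|^{\alpha-2}\Theta^2.$$

**Lemma 2.3.** *The function $\Theta$ is smooth and supported in $1\le X\le2$. For $t\in J_k$,*
$$\|\Theta\|_\infty^\alpha\le CB^2/T,\qquad\|\Theta\|_2\le T^{(1-\delta)/2},\qquad\|\nabla\Theta\|_2+\|\Theta\|_r=O(T^-),$$
$$\|\mathcal L\Theta-F(\Theta)\|_2\le T^{-3/2},\qquad\|\nabla_{t,x}V_1\|_\infty+\|\nabla_{t,x}V_2\|_\infty\le T^{-7/5}.$$

*Proof.* For every $\sigma>0$ we have $|\partial_X^ib|\lessapprox R^ib^{1-\sigma}$. This gives smoothness where $b$ vanishes and, by (2.3),
$$T^{1/\alpha}|\partial_{X,y}^\gamma\Theta|\lessapprox R^7b^{2/\alpha-\delta}e^{-|\zeta|/2R^2},\qquad|\gamma|\le2.\tag{2.7}$$
The right side has $L^2(dy)$ norm $CR^{n+6}b^\delta\lessapprox T^{\delta/4}$. Moreover,
$$\|T^{-1/\alpha}f\|_{L^2(dx)}=T^{1/2-\delta}\|f\|_{L^2(dXdy)}.$$
This proves the bounds for $\|\Theta\|_2$ and $\|\nabla\Theta\|_2$, and gives $\|\partial_1^2\Theta\|_2\lessapprox T^{-3/2-3\delta/4}$. The $L^\infty$ bound follows from (2.3), and $\|\Theta\|_r^r\le\|\Theta\|_\infty^\alpha\|\Theta\|_2^2$.

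For fixed $x_1$, $\Theta$ is obtained from $\mathcal U$ by symmetries of the $m$-dimensional equation. Hence (2.4) gives $\|(i\partial_t+\Delta_{x'})\Theta-F(\Theta)\|_2\lessapprox T^{-3/2-\delta}$. Finally, (2.3) yields $|\nabla_{x'}V_i|\lessapprox RT^{-3/2}$ and $|\partial_1V_i|+|\partial_tV_i|\lessapprox R^4T^{-2}$. ∎

### 2.3. The beam

Fix $0<\nu\le\nu_0$ and $A\in C_0^\infty((1-\nu,1+\nu))$ with $\|A\|_2=1$. Let $h(x_1)=\sum_{k\ge k_0}4^{-k}(\beta_kh_k)(4^{-k}x_1)$, and define
$$\phi(x,w)=A(w)\exp\Big(-\frac iw\int_0^{x_1}h\Big)\prod_{j=2}^nG_j,\qquad\psi(t,x)=t^{-1/2}e^{ix_1^2/4t}\phi(x,x_1/t),\quad t\ge t_0.$$
In functions of $(t,x)$, the letter $w$ stands for $x_1/t$. The function $\psi(t)$ is supported in $|w-1|\le\nu$, and by (2.1),
$$\|\psi\|_2=1,\qquad|\psi|\le Ct^{-\frac{n+1}4}e^{-c|x'|^2/t},\qquad\|\nabla_{x'}\psi\|_2+\|\partial_1\psi-\tfrac{iw}2\psi\|_2\le Ct^{-1/2}.\tag{2.8}$$
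For $t\in I_k$ its support lies in $0.71\le X\le3.15$. At both endpoints of $I_k$ it is disjoint from $1\le X\le2$.

**Lemma 2.4.** *On $I_k\times\mathbb R^n$ there is a smooth function $\psi_k=(1+O(T^-))\psi$ such that*
$$\|\psi_k\|_{L^\infty H^1}\le C,\qquad\|(\mathcal L-V_1)\psi_k\|_{L^1L^2}\le Ce^{-c\ell}.$$

*Proof.* Put $\mathcal D=\partial_1+t^{-1}\partial_w$. For any $f(x,w)$,
$$\mathcal L\big(t^{-1/2}e^{ix_1^2/4t}f(x,x_1/t)\big)=t^{-1/2}e^{ix_1^2/4t}\,(iw\partial_1+\Delta_{x'}+\mathcal D^2)f.$$
For $1/2\le X\le4$ we have $(iw\partial_1+\Delta_{x'})\phi=V_0\phi$, where $V_0=T^{-1}(gy_j^2+\beta_kh_k)$.

The function $\Psi=\int_0^\tau(K-[K])\,d\tau'$ is periodic in $\tau$, and it is $\lessapprox1$ together with each of its derivatives. Set
$$d=-\frac i{wR}\beta_k(X)\Psi(RX,X,y_j),\qquad\psi_k=(1+d)\psi.$$
Up to the factor $t^{-1/2}e^{ix_1^2/4t}$, the function $(\mathcal L-V_1)\psi_k$ equals
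$$(V_0-V_1+iw\partial_1d)\phi+d(V_0-V_1)\phi+2\nabla_{x'}d\cdot\nabla_{x'}\phi+\phi\Delta_{x'}d+\mathcal D^2((1+d)\phi).$$
By (2.1), all terms except the first contribute $\lessapprox R^{-1}+R/T$ in $L^1L^2$. For the first, we have
$$T(V_0-V_1+iw\partial_1d)=T(V_0-V_1)+\beta_k(K-[K])+R^{-1}(\beta_k'\Psi+\beta_k\partial_X\Psi),$$
evaluated at $\tau=RX$. This vanishes unless $1\le X\le2$, and there are three regions to consider.

- Where $X$ is within $1/R$ of $1$ or $2$, it is $\lessapprox1$, and $\psi(t)$ has $L^2$ norm $O(R^{-1/2})$ on this set.
- Elsewhere $\beta_k=1$. If $|y|\le\ell$, then $TV_1=K+O(T^-)$ by (2.5), so the expression is $O(e^{-c\ell})$ by (2.6).
- If $\beta_k=1$ and $|y|\ge\ell$, it is $O(B^2+|y|^2)$, and we use the Gaussian bound in (2.8).

Each region contributes $O(e^{-c\ell})$. ∎

## 3. Stability of a lens

Fix cutoffs $\chi(X)$ and $\tilde\chi(X)$ with values in $[0,1]$. We take $\chi=1$ on $[0.7,3.2]$, with support in $[0.65,3.25]$, and $\tilde\chi=1$ on $[1,2]$, with support in $[0.9,2.1]$. We consider a solution $u$ satisfying the following conditions.

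- **(H1)** $\|\nabla u(t)\|_2+\|u(t)\|_r\le\varepsilon$ for $t\in J_k$.
- **(H2)** $u(t_0)=\Theta_k(t_0)$ for $0.8\le X\le4$, and $\|u(t_0)\|_{L^2(0.5\le X\le0.8)}\le\varepsilon$.

**Theorem 3.1.** *There is $\varepsilon=\varepsilon(n,p)>0$ such that, if $k_0$ is large, $k\ge k_0$ and (H1), (H2) hold, then $z=\chi u-\Theta_k$ satisfies $\|z\|_{L^\infty(J_k;L^2)}\le\sqrt\varepsilon$ and*
$$|\langle z(t),\psi(t)\rangle-\langle z(t'),\psi(t')\rangle|\le Ce^{-c\ell},\qquad t,t'\in I_k.\tag{3.1}$$

We need two lemmas. The first controls $u$ in the empty slabs on both sides of the lens.

**Lemma 3.2.** *Let $\Omega=\{X\in[0.6,0.9]\cup[2.1,3.9]\}$. Under (H1) and (H2) with small $\varepsilon$, we have on $J_k$*
$$\|u\|_{L^\infty L^2(\Omega)}+\|u\|_{L^qL^r(\Omega)}\le C\varepsilon,\qquad\|\chi u\|_{L^\infty L^2}\le T^{1/2}.$$

*Proof.* For a real cutoff $\eta$, the local mass identity gives
$$\|\eta u(t)\|_2\le\|\eta u(t_0)\|_2+2\varepsilon|t-t_0|\,\|\nabla\eta\|_\infty.$$
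This holds first for compactly supported $\eta$, and then for $\eta=\eta(x_1)$ by approximation. It proves the bound for $\chi u$. It also shows that $\|u\|_{L^\infty L^2(\Omega_0)}\le C\varepsilon$, where $\Omega_0=\{X\in[0.55,0.95]\cup[2.05,3.95]\}$.

Define $\Omega_{i+1}$ by moving each face of $\Omega_i$ inward by $2^i/100$. Then $\Omega\subset\Omega_i$ as long as $2^i\le4T$. Let $M_i$ be the supremum of $\|u\|_{L^q(J;L^r(\Omega_i))}$ over intervals $J\subset J_k$ of length at most $2^i$. By (H1), $M_0\le\varepsilon$.

Take $\eta(x_1)$ supported in $\Omega_i$ and equal to one on $\Omega_{i+1}$, with $|\eta^{(l)}|\le C2^{-il}$. Then
$$\mathcal L(\eta u)=\eta F(u)+2\eta'\partial_1u+\eta''u+a|x|^{-2}\eta u.$$
On an interval of length at most $2^{i+1}$, the last three terms are $O(\varepsilon)$ in $L^1L^2$. The Strichartz estimates and (1.6) give
$$M_{i+1}\le C_1\varepsilon+C_1(2M_i)^{q-1},$$
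where we may take $C_1\ge1$. Since $q>2$, induction shows that $M_i\le2C_1\varepsilon$. Now take $2^i=4T$. ∎

Set $\kappa=T^{-1/100}$, $G=(\kappa^2-\Delta)^{-1}$ and $P=\kappa^2G$. The kernel of $P$ is positive, has integral one and decays exponentially on the scale $1/\kappa$. We have
$$\|\nabla Pf\|_2\le\kappa\|f\|_2,\quad\|Pf\|_r\le C\kappa^{n(\frac12-\frac1r)}\|f\|_2,\quad\|[P,V]f\|_2\le C\kappa^{-1}\|\nabla V\|_\infty\|f\|_2.\tag{3.2}$$
The second lemma says that the term $V_2\bar z$ is non-resonant at frequencies above $\kappa$.

**Lemma 3.3.** *Let $J\subset J_k$ be an interval. Suppose that $\|z_i\|_{L^\infty(J;H^1)}\le C$ and $\|\mathcal Lz_i\|_{L^1(J;H^{-1})}\le CT^{1/2}$ for $i=1,2$. Then*
$$\int_J\int\overline{V_2}\,z_1\,(1-P)z_2\,dx\,dt=O(T^-).$$

*Proof.* Since $1-P=-\Delta G$, integration by parts gives
$$\begin{aligned}i\frac d{dt}\int\overline{V_2}z_1Gz_2={}&2\int\overline{V_2}z_1(1-P)z_2+i\int\partial_t\overline{V_2}\,z_1Gz_2\\&+\int\nabla\overline{V_2}\cdot(\nabla z_1\,Gz_2-z_1\nabla Gz_2)+\int\overline{V_2}\,(\mathcal Lz_1\,Gz_2+z_1G\mathcal Lz_2).\end{aligned}$$
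Integrate over $J$. The norm of $G:H^s\to H^{s+2}$ is at most $\kappa^{-2}$. By Lemma 2.3, the boundary terms and the last three terms are therefore $\lessapprox\kappa^{-2}T^{-2/5}$. ∎

### 3.1. Mass-supercritical case

*Proof of Theorem 3.1 for $p>1+4/n$.* The function $z$ solves
$$\mathcal Lz=F(\Theta+z)-F(\Theta)+f_1+f_2+e,\tag{3.3}$$
where
$$f_1=[\Delta,\chi]u,\qquad f_2=(\chi-\chi^p)F(u),\qquad e=a|x|^{-2}\chi u-\mathcal L\Theta+F(\Theta).$$
The functions $f_1,f_2$ are supported in $\Omega$ and vanish for $0.7\le X\le3.2$. By Lemmas 2.3 and 3.2,
$$\|f_1\|_{L^1L^2}+\|f_2\|_{S'}+\|\nabla z\|_{L^\infty L^2}+\|z\|_{L^\infty L^r}\le C\varepsilon,\qquad\|e\|_{L^1L^2}\le CT^{-1/2}.$$
Also $z\in C(J_k;L^2)$ and $\|z(t_0)\|_2\le\varepsilon$.

Suppose that $\|z\|_{L^\infty L^2}\le\sqrt\varepsilon$ on $J=[t_0,t_1]\subset J_k$. Steps 1–3 improve this bound, so that it holds on all of $J_k$ by continuity. Space-time norms in these steps are taken over $J$.

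*Step 1: Strichartz bounds.* Divide $J$ into $O(B^2)$ intervals of length at most $T/B^2$. Since $|F(\Theta+z)-F(\Theta)|\le C|\Theta|^\alpha|z|+C|z|^p$, on each of them
$$\|z\|_S\le C\sqrt\varepsilon+C\|z\|_S^{q-1}.$$
By continuity, $\|z\|_S\le C\sqrt\varepsilon$ there. Summing and applying the Strichartz estimates again, we obtain
$$\|z\|_S^q+\|z\|_{L^r_{t,x}}^r\le CB^2,\qquad\|\mathcal Lz\|_{L^1L^2+S'}+\|z\|_*\lessapprox1,\tag{3.4}$$
where $\|\cdot\|_*$ is the norm of $L^\infty L^2\cap L^{2+4/n}_{t,x}\cap L^r_{t,x}$. In particular $\|\mathcal Lz\|_{L^1H^{-1}}\lessapprox T^{1/q}$, so Lemma 3.3 applies to $z$.

Write
$$F(\Theta+z)-F(\Theta)=V_1z+V_2\bar z+F(z)+\mathcal R,$$
and fix $0<\sigma<\min\{1,\alpha-4/n\}$. Considering $|z|\le|\Theta|/2$ and $|z|\ge|\Theta|/2$ separately, we find
$$|\mathcal R|\le C|\Theta|^{\alpha-\sigma}|z|^{1+\sigma}+C|\Theta|^\sigma|z|^{p-\sigma}.$$
Interpolation gives $\|f\|_{L^{2+\sigma}_{t,x}}^{2+\sigma}\le CT^{1-n\sigma/4}\|f\|_*^{2+\sigma}$ and $\|f\|_{L^{r-\sigma}_{t,x}}\le\|f\|_*$. Hence, by Hölder's inequality,
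$$\iint|\mathcal R||f|\lessapprox\big(T^{-\sigma(\frac n4-\frac1\alpha)}+T^{-\frac\sigma\alpha}\big)\|f\|_*=O(T^-)\|f\|_*.\tag{3.5}$$

*Step 2: slow waves do not reach the lens.* We claim that $v=\tilde\chi Pz$ satisfies
$$\|v\|_{L^\infty L^2}=O(T^-).\tag{3.6}$$
We have $\mathcal Lv=V_1v+V_2\bar v+\tilde\chi P(F(z)+\mathcal R)+e'$, where
$$e'=\tilde\chi P(f_1+f_2+e)+\tilde\chi[P,V_1]z+\tilde\chi[P,V_2]\bar z+[\Delta,\tilde\chi]Pz.$$
The supports of $f_1$, $f_2$ and $z(t_0)$ are at distance at least $T/10$ from that of $\tilde\chi$. The decay of the kernel of $P$, (3.2) and Lemma 2.3 therefore give $\|v(t_0)\|_2+\|e'\|_{L^1L^2}=O(T^-)$.

By (3.5), $\int|\langle\mathcal R,P\tilde\chi v\rangle|\,dt=O(T^-)$. Since $q<r$, (3.2) and (3.4) give
$$\int|\langle F(z),P\tilde\chi v\rangle|\,dt\le\|z\|_{L^r_{t,x}}^p\|z\|_S^{q/r}\|Pz\|_{L^\infty L^r}^{1-q/r}=O(T^-).$$
The $L^2$ identity for $v$ and Gronwall's inequality now yield $\|v\|_{L^\infty L^2}^2\le e^{CB^2}O(T^-)$, which proves (3.6).

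*Step 3: the mass of $z$.* We use $\frac d{dt}\|z\|_2^2=2\operatorname{Im}\langle\mathcal Lz,z\rangle$. The terms $V_1z$ and $F(z)$ do not contribute. Neither does $f_2$, because $z=\chi u$ on its support. The term $f_1$ contributes $O(\varepsilon^{3/2})$, while $e$ and $\mathcal R$ contribute $O(T^-)$.

Since $\tilde\chi=1$ on the support of $V_2$, Lemma 3.3 and (3.6) give
$$\iint\overline{V_2}\,z^2=\iint\overline{V_2}\,z\,(1-P)z+\iint\overline{V_2}\,z\,v=O(T^-).\tag{3.7}$$
Thus $\|z(t_1)\|_2^2\le C\varepsilon^{3/2}+O(T^-)\le\varepsilon/2$, provided $\varepsilon$ is small and $k_0$ is large. This closes the bootstrap.

*Step 4: testing against the beam.* On $I_k$, the functions $f_1,f_2$ vanish on the support of $\psi_k$. Hence
$$i\frac d{dt}\langle z,\psi_k\rangle=\langle V_2\bar z+F(z)+\mathcal R+e,\psi_k\rangle-\langle z,(\mathcal L-V_1)\psi_k\rangle.$$
Integrate from $t'$ to $t$. The last term is $O(e^{-c\ell})$ by Lemma 2.4. The $V_2$ term is $O(T^-)$ by the argument for (3.7), now with $z_1=\psi_k$ and $z_2=z$.

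By (2.8), $\|\psi_k\|_{L^s_{t,x}}^s\le CT^{1-(n+1)(s-2)/4}$ for $s\ge2$. Thus $\|\psi_k\|_*\le C$ and $\|\psi_k\|_{L^r_{t,x}}=O(T^-)$. By (3.4) and (3.5), the other terms are also $O(T^-)$. Since $\|\psi_k-\psi\|_2=O(T^-)$, we obtain (3.1). ∎

### 3.2. Mass-critical case

Let $(n,p)=(2,3)$. We use the spaces $U^2_\Delta\subset V^2_\Delta\subset L^\infty L^2\cap L^4_{t,x}$ and the following standard facts (see [HHK, Section 2]).

- **(a)** On an interval starting at $t'$, $\|f\|_{U^2_\Delta}\le C\|f(t')\|_2+C\sup|\int\langle\mathcal Lf,\varphi\rangle dt|$, where the supremum is over $\|\varphi\|_{V^2_\Delta}\le1$.
- **(b)** Linear and bilinear $L^2_t$ estimates for free solutions extend to $U^2_\Delta$.
- **(c)** If $f$ has frequencies $|\xi|\sim N'$ and $\varphi$ has frequencies $|\xi|\le2N$ with $N\le N'$, then $\|f\varphi\|_{L^2_{t,x}}\le C(N/N')^{1/4}\|f\|_{U^2_\Delta}\|\varphi\|_{V^2_\Delta}$.

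Fact (c) follows from Bourgain's estimate [Bo], which has exponent $1/2$ for free solutions, and the interpolation result [HHK, Proposition 2.20].

*Proof of Theorem 3.1 for $(n,p)=(2,3)$.* The proof of (3.4) is unchanged, and now $\mathcal R=2\Theta|z|^2+\bar\Theta z^2$. In Step 4 we replace (3.5) by
$$\iint|\mathcal R||\psi_k|\le CT\|\Theta\|_{L^\infty_{t,x}}\|\psi_k\|_{L^\infty_{t,x}}\lessapprox T^{-1/4}.$$
It remains to prove (3.6) and
$$\operatorname{Im}\iint\mathcal R\bar z=\operatorname{Im}\iint\Theta|z|^2\bar z=O(T^-).\tag{3.8}$$
Put $\tilde z=\tilde\chi z$. Then $\tilde z(t_0)=0$ and
$$\mathcal L\tilde z=V_1\tilde z+V_2\bar{\tilde z}+\mathcal V\tilde z+\tilde\chi e+[\Delta,\tilde\chi]z,\qquad\mathcal V=2\Theta\bar z+\bar\Theta z+|z|^2.$$
By (3.4) and (a), $\|\mathcal V\|_{L^2_{t,x}}\le CB$ and $\|\tilde z\|_{U^2_\Delta}\lessapprox1$.

*Step 1: proof of (3.6).* Let $\tilde z=\sum_N\tilde z_N$, $N=\kappa,2\kappa,4\kappa,\dots$, be a Littlewood–Paley decomposition whose first piece contains all frequencies below $\kappa$. Set
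$$\|\tilde z\|_Y=\sup_N(\kappa/N)^{1/8}\|\tilde z_N\|_{U^2_\Delta}.$$
We estimate $\tilde z_N$ by (a) on a subinterval of $J$ starting at $t'$. The contributions are as follows.

- In the three potential terms, the pieces $\tilde z_{N'}$ with $N'\le8N$ are bounded by Hölder's inequality in $L^\infty L^2$ and $L^4_{t,x}$.
- For $N'>8N$ we apply (c) to the $\mathcal V$ term. The sum over $N'$ converges because $1/4>1/8$.
- For $V_1$ and $V_2$, the part $N'>8N$ is a commutator. Its $L^1L^2$ norm is at most $CT\kappa^{-1}\|\nabla V_i\|_{L^\infty_{t,x}}=O(T^-)$.
- The frequency $N$ part of $[\Delta,\tilde\chi]z$ has $L^1L^2$ norm $O(\min\{N,1\})$.

Consequently,
$$\|\tilde z\|_Y\le C\sup_N(\kappa/N)^{1/8}\|\tilde z_N(t')\|_2+C\big(\|V_1\|_{L^1L^\infty}+\|\mathcal V\|_{L^2_{t,x}}\big)\|\tilde z\|_Y+O(T^-).$$
Split $J$ into $O(B^2)$ intervals on which the middle term can be absorbed. This gives $\|\tilde z\|_Y\le e^{CB^2}O(T^-)=O(T^-)$ on each of them. Hence $\|P\tilde z\|_{L^\infty L^2}=O(T^-)$, and (3.6) follows from (3.2).

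*Step 2: proof of (3.8).* Let $z^\flat$ be the Fourier restriction of $\tilde z$ to $\{|\xi_1|\ge\kappa,\ |\xi_2|\le T^{-1/4}\}$. We first show that
$$\|\Theta(\tilde z-z^\flat)\|_{L^2_{t,x}}=O(T^-).\tag{3.9}$$
The part with $|\xi_1|<\kappa$ and $|\xi_2|\le T^{-1/4}$ is handled by Step 1. For $|\xi_2|>T^{-1/4}$ we use (b) and the smoothing estimate
$$\sup_{x_2}\||D_2|^{1/2}e^{it\Delta}f\|_{L^2_{t,x_1}}\le C\|f\|_2.$$
By (2.3), $|\Theta|\lessapprox T^{-1/2}R^2(1+|y|)^{-1}$, so $\|\Theta\|_{L^2_{x_2}L^\infty_{t,x_1}}\lessapprox R^2T^{-1/4}$. This part is therefore $\lessapprox R^2T^{-1/8}$, and (3.9) follows.

By (3.9) and the $L^4$ bounds, we may replace $z$ by $z^\flat$ in the second integral of (3.8). The identity of Ozawa and Tsutsumi [OT] on the line states that
$$\big\||D|^{1/2}\big(e^{it\partial^2}f\ \overline{e^{it\partial^2}g}\big)\big\|_{L^2_{t,x}}=c\|f\|_2\|g\|_2.$$
Together with the Cauchy–Schwarz inequality in $\xi_2$ and (b), it gives
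$$\big\||D_1|^{1/2}|z^\flat|^2\big\|_{L^2_{t,x}}\lessapprox T^{-1/8}.$$
Let $\Pi$ be a smooth multiplier in $\xi_1/\kappa$, equal to one for $|\xi_1|\le\kappa/2$ and supported in $|\xi_1|<\kappa$. Then $\Pi(\Theta\overline{z^\flat})=[\Pi,\Theta]\overline{z^\flat}$. By (2.7), its $L^2_{t,x}$ norm is $\lessapprox\kappa^{-1}R^7T^{-1}$. Since $\|\Theta z^\flat\|_{L^2_{t,x}}\le CB$, splitting with $\Pi$ and $1-\Pi$ gives
$$\Big|\iint\Theta\overline{z^\flat}\,|z^\flat|^2\Big|\lessapprox\kappa^{-1}R^7T^{-1}+\kappa^{-1/2}T^{-1/8}.$$
This proves (3.8). ∎

## 4. Proof of the main theorem

*Proof of Theorem 1.1.* By time translation, we may prescribe the data at $t_0$. Below, $o(1)$ refers to $k_0\to\infty$ and is uniform in $t$.

*Step 1: the data.* For $f\in C_0^\infty(\mathbb R^n)$ and $\mu>0$, set
$$u(t_0)=f+\mu\psi(t_0)+\sum_{k\ge k_0}\Theta_k(t_0).\tag{4.1}$$
This function is smooth, and for large $k_0$ the summands have disjoint supports. By Lemma 2.3 and (2.8),
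$$E(u(t_0))\le E(f)+\tfrac18(1+\nu)^2\mu^2+o(1),\qquad\|u(t_0)-f\|_{\mathcal E}\le\mu+o(1).\tag{4.2}$$
Suppose that $E(f)$ and $\mu$ are small and $k_0$ is large. The energy bound and Hardy's inequality then give (H1) for all $k\ge k_0$, and (H2) holds by construction.

*Step 2: the beam persists.* At the endpoints of $I_k$ we have $\langle z,\psi\rangle=\langle u,\psi\rangle$, and $\langle u(t_0),\psi(t_0)\rangle=\mu$. Summing (3.1), we obtain $\langle z(t),\psi(t)\rangle=\mu+o(1)$ for all $k\ge k_0$ and $t\in I_k$.

Put $\varphi=\psi/w$. By (2.8), $\|\varphi\|_2\le(1-\nu)^{-1}$ and $\|\partial_1\varphi-\frac i2\psi\|_2\le Ct^{-1/2}$. Since $u=\Theta_k+z$ near the support of $\varphi$,
$$\langle\partial_1u,\varphi\rangle=\langle\partial_1\Theta_k,\varphi\rangle-\langle z,\partial_1\varphi\rangle=\frac{i\mu}2+o(1),\qquad t\ge t_0.\tag{4.3}$$

The $L^2$ norm of $\varphi$ on $|x'|\ge\rho\sqrt t$ is $O(e^{-c\rho^2})$. Therefore
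$$\|\partial_1u(t)\|_{L^2(|x_1-t|\le\nu t,\ |x'|\le\rho\sqrt t)}\ge\tfrac12(1-\nu)\mu-o(1)-Ce^{-c\rho^2}.\tag{4.4}$$

Next, $\|\nabla_{x'}\varphi\|_2\le Ct^{-1/2}$. For any $u_+\in\dot H^1$ and real $\Xi$, it follows that
$$|\langle\partial_1e^{i\Xi(t,D)}u_+,\varphi(t)\rangle|\le C\|\widehat{\partial_1u_+}\|_{L^2(|\xi'|\le t^{-1/4})}+Ct^{-1/4}\|u_+\|_{\dot H^1}\to0$$
as $t\to\infty$. Together with (4.3), this gives
$$\liminf_{t\to\infty}\|u(t)-e^{i\Xi(t,D)}u_+\|_{\dot H^1}\ge\tfrac12(1-\nu)\mu-o(1).\tag{4.5}$$
By (1.3), the same bound holds for $e^{-itH_a}u_+$.

*Step 3: conclusion.* Take $f=0$. Choose $\nu$ small in terms of $\theta$, fix a small $\mu$, and then take $k_0$ and $\rho$ large. After translating time and doubling $\nu$ and $\rho$, the estimates (4.2), (4.4) and (4.5) give (1.4) and (1.5) with $v=1$ and $E_0=E(u(t_0))$.

The scaling $u\mapsto\lambda^{2/\alpha}u(\lambda^2t,\lambda x)$ preserves (1.1). It replaces $v$ by $\lambda v$ and multiplies the energy by $\lambda^{4/\alpha+2-n}$. This exponent is positive, so every $E_0>0$ is attained.

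Finally, $C_0^\infty$ is dense in $\mathcal E$, and each $f\in C_0^\infty$ can be rescaled to have small energy. By (4.2) and (4.5), the data (4.1), with $\mu$ small and then $k_0$ large, are arbitrarily close to $f$ and have positive lower limits. Undoing the scaling proves the density statement. ∎

## Appendix A. A truncated dark soliton

*Proof of Lemma 2.2.* Throughout, $0\le s\le3B^2$, so that every Gronwall factor $e^{Cs}$ is $\lessapprox1$. Here $\partial_1=\partial_{\zeta_1}$, and $M$ is a large fixed integer.

*Step 1: a shallow soliton.* Let $\mathcal G(\varrho)=\int_1^\varrho(\sigma^{\alpha/2}-1)\,d\sigma$ and $c_0=(\alpha-\tau_0^2)^{1/2}$, with $\tau_0>0$ small. Consider
$$(\varrho')^2=4\varrho\,\mathcal G(\varrho)-c_0^2(\varrho-1)^2=(\varrho-1)^2\Big(\tau_0^2+\frac{\alpha(\alpha+4)}6(\varrho-1)+O((\varrho-1)^2)\Big).$$
This equation has a smooth even homoclinic solution with $1-C\tau_0^2\le\varrho<1$. It tends to $1$ exponentially, and $\int(\varrho-1)^2=O(\tau_0^3)$. The function $Q=\sqrt\varrho\,e^{i\vartheta}$, with $\vartheta'=\frac{c_0}2(1-1/\varrho)$, solves
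$$-ic_0Q'+Q''=(|Q|^\alpha-1)Q.$$
We set $W=1-|Q|^\alpha$.

Let $E_1(f)=\int_{\mathbb R}(|f'|^2+\mathcal G(|f|^2))$. Then $E_1(Q)=2\int\mathcal G(\varrho)=O(\tau_0^3)$. Since $E_1(f)\ge2\int|f'|\,\mathcal G(|f|^2)^{1/2}$, every $f\in1+H^1(\mathbb R)$ with small $E_1(f)$ satisfies $1/2\le|f|\le2$.

*Step 2: truncation of the soliton.* Take $\chi_0\in C_0^\infty(\mathbb R^m)$ with values in $[0,1]$ and $\chi_0=1$ on the ball of radius $2$. Set
$$Z_*=\exp\big(\chi_0(\zeta/R)\log Q(\zeta_1)\big)-1,\qquad\log Q=\tfrac12\log\varrho+i\vartheta.$$
Let $\mathcal N\in C_0^\infty(\mathbb C)$ agree with $(|1+Z|^\alpha-1)(1+Z)$ for $1/4\le|1+Z|\le4$. Write $\zeta=(\zeta_1,RY)$, where $Y$ is absent if $m=1$, and consider
$$i\partial_sZ-ic_0\partial_1Z+\partial_1^2Z+\lambda\Delta_YZ=\mathcal N(Z),\qquad Z|_{s=0}=Z_*.$$
Let $Z$ be the solution for $\lambda=R^{-2}$ and $Z^0$ the solution for $\lambda=0$. In the variables $(\zeta_1,Y)$ we have $\|Z_*\|_{H^M}\le CR^{1/2}$. By Moser's estimate, both solutions exist and are $\lessapprox R^{1/2}$ in $H^M$ as long as they are bounded by $5$.

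For each $Y$, $E_1(1+Z_*)\le C\tau_0^3+C_{\tau_0}/R$. Fix $\tau_0$ small. Conservation of $E_1$ then gives $1/2\le|1+Z^0|\le2$ for all $s$. Gronwall's inequality gives $\|Z-Z^0\|_{L^2(d\zeta_1dY)}\lessapprox R^{-3/2}$, and interpolation with the $H^M$ bound gives $\|Z-Z^0\|_\infty\lessapprox R^{-1}$. By continuity, $Z$ exists on $[0,3B^2]$ and $1/4\le|1+Z|\le4$. By the Sobolev embedding and the equation, all derivatives of $Z$ are bounded, and those of order at most two in $(s,\zeta)$ are $\lessapprox R$.

Suppose that $|Y|\le1$. Then $1+Z_*=Q$ for $|\zeta_1|\le R$. For $|\zeta_1|\ge R$, the function $\log Q$ is exponentially close to an imaginary constant on each side. Thus $Z_*$ solves the stationary equation with $\lambda=0$ up to an error $O(R^{-1/2})$ in $L^2(d\zeta_1)$. Hence $\|Z^0-Z_*\|_{L^2(d\zeta_1)}\lessapprox R^{-1/2}$. The $\zeta_1$-derivative of this difference is bounded in $L^2(d\zeta_1)$, so its supremum is $\lessapprox R^{-1/4}$. Therefore
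$$1+Z=Q(\zeta_1)+O(T^-),\qquad|\zeta|\le R.\tag{A.1}$$

Return to the variable $\zeta$ and put $\varpi=(1+|\zeta/R|^2)^{1/2}$. The weighted $L^2$ identity and interpolation give
$$\frac d{ds}\|\varpi^MZ\|_2\le C\|\varpi^MZ\|_2+C\|\varpi^{M-1}\nabla Z\|_2\le C\|\varpi^MZ\|_2+C\|Z\|_{H^M}.$$
Both weighted norms are thus $\lessapprox R^{m/2}$, and
$$\|Z\|_{H^1(|\zeta|\ge R^2)}\lessapprox R^{m/2+1-M}.\tag{A.2}$$

*Step 3: truncation of the background.* Let $\omega_0\ge0$ be smooth on $\mathbb R^m$, zero on the unit ball and equal to $|\cdot|$ outside the ball of radius $2$. We look for $\Phi=\sum_{l=0}^MR^{-2l}\Phi_l(s,\zeta/R^2)$ such that
$$\mathcal S:=i\partial_s\Phi-ic_0\partial_1\Phi+\Delta\Phi+\nabla\Phi\cdot\nabla\Phi-(e^{\alpha\operatorname{Re}\Phi}-1)$$
is small. Take $\Phi_0=-\omega_0-is(e^{-\alpha\omega_0}-1)$. For $l\ge1$, the coefficient of $R^{-2l}$ in $\mathcal S$ vanishes if
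$$i\partial_s\Phi_l-\alpha e^{-\alpha\omega_0}\operatorname{Re}\Phi_l=\mathcal P_l.$$
Here $\mathcal P_l$ is a polynomial in $e^{-\alpha\omega_0}$, the spatial derivatives of $\Phi_0$, and $\Phi_1,\dots,\Phi_{l-1}$ with their derivatives.

We solve with zero data, first for the real part and then for the imaginary part. Each $\Phi_l$ with $l\ge1$ is then a polynomial in $s$. Its coefficients are bounded with all their derivatives and vanish on the unit ball. Thus $\Phi=0$ for $|\zeta|\le R^2$, and
$$|e^\Phi|\le Ce^{-|\zeta|/R^2},\qquad|\mathcal S|\lessapprox R^{-2M}.$$

Now set
$$\mathcal U=e^{-ic_0\zeta_1/2-i(1+c_0^2/4)s}\,e^\Phi(1+Z).$$
The derivative bounds and (2.3) follow from the above, and (2.5) follows from (A.1). Finally,
$$i\partial_s\mathcal U+\Delta\mathcal U-F(\mathcal U)=\mathcal U\Big(\mathcal S+\frac{2\nabla\Phi\cdot\nabla Z}{1+Z}-(e^{\alpha\operatorname{Re}\Phi}-1)(|1+Z|^\alpha-1)\Big).$$
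The last two terms vanish for $|\zeta|\le R^2$. By (A.2), the right side is $\lessapprox R^{m+1-M}$ in $L^2$. Since $R$ is a fixed positive power of $T$, this gives (2.4) for large $M$. ∎
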